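\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\O}{\mathcal O}
\newcommand{\Ob}{\overline{\mathcal O}}
\newcommand{\dO}{\partial\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\e}{\varepsilon}
\newcommand{\dn}{\partial_\nu}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\sn}{~\hfill$\square$\medskip}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1.}}

\begin{document}

\title{\bf Hysteresis in Boundary Ergodic Problems: Fully Nonlinear Equations with Random Neumann Conditions Oscillating in the Unknown}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study uniformly elliptic and parabolic equations in a half-space, with a Neumann condition which is a random function of both the position and the unknown. This is the classical model of a contact line on a disordered wall. We prove that the boundary ergodic costs fill a deterministic interval, and that the parabolic problem homogenizes almost surely to a dry friction law whose thresholds are the end points of this interval. Under a dynamical boundary condition, the same thresholds separate pinning from motion at positive speed, with no intermediate regime. The results hold in every dimension and require no convexity.
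\end{abstract}

\section{Introduction}

This article deals with boundary ergodic problems in which the boundary condition oscillates in the unknown itself. The model is
\begin{equation}\label{stat}
F(D^2v)=0\quad\hbox{in }\O,\qquad \dn v=g(x',v)\quad\hbox{on }\dO .
\end{equation}
Here $\O=\{x=(x',x_n)\in\R^n: x_n>0\}$ with $n\ge2$, $\dn=-\partial_{x_n}$, the operator $F$ is uniformly elliptic, and $g(x',z)$ is a bounded stationary random field. We write $D'$ for the gradient in $x'$, and we say that the affine function
$$\ell_{p,q}(x)=p\cdot x'-qx_n$$
and its translates have \emph{slope} $(p,q)$. Given $p$, we call $\mu$ a \emph{boundary ergodic cost} if (\ref{stat}) has a solution $v=\ell_{p,\mu}+o(|x|)$. The function $w=v+\mu x_n$ then satisfies $g(x',w)-\dn w=\mu$ on $\dO$, so that $\mu$ is an unknown constant in the boundary condition.

Such constants were introduced by Arisawa \cite{A}, for boundary conditions that do not depend on the unknown. Barles \& Da Lio \cite{BDL} proved their existence and uniqueness for general equations in bounded domains. They also connected them with the long time behavior of two evolution problems, the second of which has a dynamical boundary condition. Homogenization was a principal motivation, and it was carried out for periodic data by Barles, Da Lio, Lions \& Souganidis \cite{BDLS} and Choi \& Kim \cite{CK}, and for random data by Feldman, Kim \& Souganidis \cite{FKS}. In all these works the cost is a single number. We have two reasons for allowing $g$ to oscillate in $z$, which destroys this uniqueness.

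The first one is contact angle hysteresis. In the small slope model of Joanny \& de Gennes \cite{JdG}, $F(D^2v)=-\Delta v$, the graph of $v$ is a liquid surface, and $g$ records the defects of the wall. One expects the solutions of
\begin{equation}\label{eps}
\left\{\begin{array}{ll}
u^\e_t+F(D^2u^\e)=0&\hbox{in }\O\times(0,\infty),\\[2pt]
\dn u^\e=g(x'/\e,u^\e/\e)&\hbox{on }\dO\times(0,\infty),\\[2pt]
u^\e(\cdot,0)=u_0&\hbox{in }\Ob
\end{array}\right.
\end{equation}
to obey in the limit a law with an advancing angle and a receding angle, between which the contact line does not move. For stationary problems in periodic media, such intervals of angles were studied by Caffarelli \& Mellet \cite{CM} and Feldman \cite{F}. For (\ref{eps}), the closest result is that of Feldman \& Huang \cite{FH}. They treat the heat equation with $g=g(z)$ periodic, a case in which pinning occurs only at zero tangential slope. We know of no homogenization result for (\ref{eps}) in a random medium.

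The second reason is the depinning transition. If $F(D^2w)=-\Delta w$ in $\O$ and the boundary condition is $w_t+\dn w=g(x',w)$, the trace $h$ of $w-\ell_{0,q}$ solves
\begin{equation}\label{line}
h_t+(-\Delta)^{1/2}h=g(x',h)-q ,
\end{equation}
the equation of a long range elastic interface driven by the force $-q$. It is expected that one critical force separates pinning from motion at positive speed. For this and related random models, the rigorous results concern the two extreme regimes. Pinning under small forces is proved by Dirr, Dondl \& Scheutzow \cite{DDS} and Dondl, Scheutzow \& Throm \cite{DST}, and positive speed under large forces by Dondl \& Scheutzow \cite{DS}. Bodineau \& Teixeira \cite{BT} give a finite size criterion for positive speed in discrete models. To our knowledge, an intermediate phase has not been excluded for (\ref{line}).

We answer both questions for a class of media containing the random phase model and Poisson clouds of defects. We construct deterministic Lipschitz functions $\mu_-(p)\le\mu_+(p)$ with the following almost sure properties.
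\begin{itemize}
\item The solutions of (\ref{eps}) converge to the unique solution of a problem whose boundary condition is a hysteresis law with thresholds $\mu_\pm(D'u)$ (Theorem~\ref{hom}).
\item Up to its end points, $[\mu_-(p),\mu_+(p)]$ is the set of boundary ergodic costs (Theorem~\ref{erg}). It can be arbitrarily long (Theorem~\ref{long}).
\item Under the dynamical condition, the interface is pinned when $q$ is inside this interval, and has a positive speed when $q$ is outside (Theorem~\ref{dyn}).
\end{itemize}

The proofs rest on the maximum principle and on three ingredients. First, the critical slope of a large box is a Lipschitz function of the medium for the supremum norm. A theorem of Austin \cite{Au}, together with an averaging over translations in the spirit of \cite{BKS}, shows that it is almost deterministic. Second, bending the medium hardly changes its law. This is a form of the statistical tilt symmetry used by physicists \cite{NF}, and it turns a flat barrier into a strict one. Third, a renormalization carries the information from one scale to all larger ones. As usual in percolation theory (compare \cite{BT}), one bad region is tolerated at each step. We neutralize it with an explicit sublinear subsolution. The idea of reading viscosity inequalities at a fixed positive scale is borrowed from Caffarelli \& Souganidis \cite{CS}.

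We treat only flat boundaries and we give no rate of convergence. The strict inequality $\mu_-<\mu_+$ is proved only for the random phase model with strong disorder.

Section~\ref{Shom} contains the assumptions and the homogenization result, which is deduced from a key proposition. This proposition is proved in Section~\ref{Skey}. Section~\ref{Serg} describes the set of boundary ergodic costs, and Section~\ref{Sdyn} treats the dynamical boundary condition. The Appendix contains the comparison arguments and the known results that we use.

\section{Homogenization to a hysteresis law}\label{Shom}

We fix $0<\lambda\le\Lambda$ and denote by $\M^+(N)$ and $\M^-(N)$ the supremum and the infimum of ${\rm Tr}(AN)$ over $\lambda I\le A\le\Lambda I$. The following assumptions are in force throughout, with constants $G>0$ and $K\ge1$.

\smallskip
\noindent{\bf (F1) (Uniform ellipticity)} $F$ is positively homogeneous of degree one and
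$$-\M^+(N)\le F(M+N)-F(M)\le-\M^-(N)\quad\hbox{for all symmetric }M,N .$$

\noindent{\bf (G1) (Regularity)} Every realization $g:\R^{n-1}\times\R\to[-G,G]$ is $K$-Lipschitz.

\smallskip
\noindent{\bf (G2) (Local dependence on continuous variables)} We have $g=g(\cdot,\cdot\,;\xi)$, where $\xi=(\xi_{ij})$ is an i.i.d.\ family indexed by $\Z^{n-1}\times J$ and $J$ is at most countable. The $\xi_{ij}$ take values in a compact metric space $(X,d)$, and the support of their law is connected and locally connected. Moreover
\begin{itemize}
\item $g(x'+k,z;\xi)=g(x',z;(\xi_{i+k,j}))$ for $k\in\Z^{n-1}$;
\item $g(x',z;\xi)$ depends only on the $\xi_{ij}$ with $|i-x'|\le K$, and on finitely many of them when $(x',z)$ stays in a bounded set;
\item $\|g(\cdot\,;\xi)-g(\cdot\,;\tilde\xi)\|_\infty\le K\sup_{i,j}d(\xi_{ij},\tilde\xi_{ij})$.
\end{itemize}

\noindent{\bf (G3) (Stability under shear)} For every Lipschitz function $\psi:\R^{n-1}\to\R$, one can couple $g$ with a field $g'$ of the same law so that
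$$|g(x',z+\psi(x'))-g'(x',z)|\le K\,{\rm Lip}(\psi)\quad\hbox{for all }(x',z).$$

For constant $\psi$, {\bf (G3)} is stationarity in $z$. No independence in the variable $z$ is required. Here are two examples, in which $\chi\ge0$ is Lipschitz with compact support.

\smallskip
\emph{The random phase model} is
\begin{equation}\label{phase}
g(x',z)=b\sum_{i\in\Z^{n-1}}\chi(x'-i)\sin(z+\theta_i),
\end{equation}
with $b>0$ and $\theta_i$ independent and uniform in $X=\R/2\pi\Z$. For {\bf (G3)}, take $\theta_i'=\theta_i+\psi(i)$.

\emph{Poisson defects} are given by $g(y)=\pm\max_k s_k\chi(y-Y_k)$, where $y=(x',z)$ and $(Y_k,s_k)$ is a homogeneous Poisson process in $\R^n\times[0,1]$. For {\bf (G3)}, we apply to the points the volume preserving map $(x',z)\mapsto(x',z-\psi(x'))$. For {\bf (G2)}, $\xi_{ij}$ is the maximum over the points of the unit cube $(i,j)\in\Z^{n-1}\times\Z$, translated to the origin. Its support $X$ is the uniform closure of the finite maxima, which is compact. Its balls are connected, as the paths $t\mapsto\max(f,t\tilde f)$, $0\le t\le1$, show.

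\smallskip
The limit problem is
\begin{equation}\label{lim}
\left\{\begin{array}{ll}
u_t+F(D^2u)=0&\hbox{in }\O\times(0,\infty),\\[2pt]
\mu_-(D'u)\le\dn u\le\mu_+(D'u)&\hbox{on }\dO\times(0,\infty),\\[2pt]
\dn u=\mu_-(D'u)\hbox{ if }u_t>0,\quad \dn u=\mu_+(D'u)\hbox{ if }u_t<0&\hbox{on }\dO\times(0,\infty).
\end{array}\right.
\end{equation}
All solutions are understood in the viscosity sense \cite{CIL}. For a supersolution $u$ of (\ref{lim}), the boundary condition means the following. At a boundary minimum point of $u-\phi$ where $\phi_t+F(D^2\phi)<0$, we have $\dn\phi\ge\mu_-(D'\phi)$, and $\dn\phi\ge\mu_+(D'\phi)$ if in addition $\phi_t<0$. Symmetrically, at a boundary maximum point where $\phi_t+F(D^2\phi)>0$, a subsolution satisfies $\dn\phi\le\mu_+(D'\phi)$, and $\dn\phi\le\mu_-(D'\phi)$ if $\phi_t>0$.

\begin{theor}\label{hom}
Assume {\bf (F1)} and {\bf (G1)}--{\bf (G3)}. There exist deterministic $K$-Lipschitz functions $\mu_\pm:\R^{n-1}\to[-G,G]$, with $\mu_-\le\mu_+$, such that the following holds almost surely. For every bounded, uniformly continuous $u_0$, the solutions $u^\e$ of (\ref{eps}) converge locally uniformly in $\Ob\times[0,\infty)$, as $\e\to0$, to the unique solution of (\ref{lim}) with initial data $u_0$.
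\end{theor}

Here solutions are bounded on bounded time intervals. To cover Section~\ref{Sdyn} at the same time, we consider for $\sigma\in\{0,1\}$ the problem
\begin{equation}\label{E}
(1-\sigma)u_t+F(D^2u)=0\quad\hbox{in }\O,\qquad \sigma u_t+\dn u=g(x',u)\quad\hbox{on }\dO .
\end{equation}
For $y\in\dO\simeq\R^{n-1}$ we set $B_R^+(y)=\{x\in\Ob:|x-y|\le R\}$. A supersolution in $B_R^+(y)\times[-T,0]$ is a lower semicontinuous function on this set which satisfies the viscosity inequalities where $|x-y|<R$ and $t>-T$. At $t=0$ the test is one-sided; as is well known, restrictions of supersolutions have this property. We also set
$$C_0=G+3,\qquad \mathcal C(p_0,q)=\{(p_1,q_1):\,-G-1\le q_1\le q-K|p_1-p_0|\}.$$

The next result says that, at a large scale, a supersolution cannot rest on a plane whose normal slope is below $\mu_-$. Nor can it descend to a plane whose normal slope is below $\mu_+$.

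\begin{prop}\label{key}
There are functions $\mu_\pm$ as in Theorem~\ref{hom} with the following property. Fix $\sigma\in\{0,1\}$, $p_0\in\R^{n-1}$ and $q_*\ge-G-1$.
\begin{enumerate}
\item[(i)] Let $q_*<\mu_-(p_0)$. There exist $\tau\ge1$ and $c\in[0,1]$, with $c=0$ if $\sigma=0$ and $c>0$ if $\sigma=1$, such that the following holds almost surely for all large $R$. Let $x_0\in\dO$, and let $\ell$ be affine with slope in $\mathcal C(p_0,q_*)$ and $|x_0|+|\ell(x_0)|\le R^4$. If $u$ is a supersolution of (\ref{E}) in $B_{2R}^+(x_0)\times[-\tau R^{2-\sigma},0]$ and $u\ge\ell+ct-\frac14$, then $u(x_0,0)>\ell(x_0)$.
\item[(ii)] Let $q_*<\mu_+(p_0)$. Almost surely, for all large $R$ and all $x_0,\ell$ as in (i), the same conclusion holds for every supersolution in $B_{2R}^+(x_0)\times[-T,0]$, with $T\ge1$ arbitrary, such that $u\ge\ell-\frac14$ everywhere and $u\ge\ell+C_0R$ for $t<1-T$.
\end{enumerate}
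The same statements hold for the reflected data $\check F(M)=-F(-M)$ and $\check g(x',z)=-g(x',-z)$, with the thresholds $\check\mu_\pm(p)=-\mu_\mp(-p)$.
\end{prop}

\noindent{\bf Proof of Theorem~\ref{hom}.} We work on the event of probability one where Proposition~\ref{key} holds for all rational $p_0,q_*$, both for $(F,g)$ and for $(\check F,\check g)$.

\step{1} Let $\eta>0$, and let $\varphi$ have bounded derivatives up to order two and satisfy $|\varphi-u_0|\le\eta$. For $C$ and then $C'$ large, the functions $\varphi\pm(\eta+\eta e^{-Cx_n/\eta}+C't)$ are a supersolution and a subsolution of (\ref{eps}) for every $\e$. Hence $\underline u=\liminf_*u^\e$ and $\overline u=\limsup^*u^\e$ are bounded on bounded time intervals, and both equal $u_0$ at $t=0$.

\step{2} We show that $\underline u$ is a supersolution of (\ref{lim}). This step uses only that the $u^\e$ are locally uniformly bounded supersolutions. The interior inequality is standard. Let $\underline u-\phi$ have a strict local minimum at $(\bar x,\bar t)\in\dO\times(0,\infty)$, where $\phi_t+F(D^2\phi)<0$, and let $(p,q)$ be the slope of $\phi$ at this point. Along a subsequence, $u^\e-\phi$ attains its minimum over a fixed neighborhood at points $(x_\e,t_\e)\to(\bar x,\bar t)$. Necessarily $x_\e\in\dO$ and $\dn\phi(x_\e,t_\e)\ge-G$. Set
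$$u(x,t)=\e^{-1}u^\e(\e x,t_\e+\e^2t),\qquad x_0=x_\e/\e,\qquad R=\e^{-1/3}.$$
Let $\ell$ be the affine function with $\ell(x_0)=u(x_0,0)$ and $D\ell=D\phi(x_\e,t_\e)$. Then $u$ is a supersolution of (\ref{E}) with $\sigma=0$, and $|x_0|+|\ell(x_0)|\le R^4$ for small $\e$.

Suppose that $q<\mu_-(p)$. We choose rational $p_0,q_*$ with $q+K|p-p_0|<q_*<\mu_-(p_0)$, so that the slope of $\ell$ belongs to $\mathcal C(p_0,q_*)$ for small $\e$. In $B_{2R}^+(x_0)\times[-\tau R^2,0]$ we have $u\ge\ell-C(1+\tau)\e R^2\ge\ell-\frac14$. This contradicts (i).

Suppose that $q<\mu_+(p)$ and $\phi_t(\bar x,\bar t)<0$, and choose $p_0,q_*$ in the same way. For some $\theta>0$, and with $T=\theta\e^{-2}$, we have $u\ge\ell-C\e R^2+\theta\e|t|$ in $B_{2R}^+(x_0)\times[-T,0]$. Since $\e T\gg R$, this contradicts (ii).

\step{3} Applying Step 2 to $-u^\e$ and the reflected data shows that $\overline u$ is a subsolution of (\ref{lim}). Lemma~\ref{comp} in the Appendix gives $\overline u\le\underline u$, and also the uniqueness.\sn

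\section{The thresholds: from one scale to all scales}\label{Skey}

This section contains the proof of Proposition~\ref{key}.

\subsection{The critical slopes of a box}

Let $\omega_r(x)=r-|x'|^2/r-x_n$ and $D_r=\{x\in\Ob:\omega_r(x)\ge0\}$. We call $D_r\cap\{\omega_r=0\}$ the \emph{lid}. Note that $B_{r/2}^+(0)\subset D_r\subset B_r^+(0)$, $\M^+(D^2\omega_r)<0$ and $\dn\omega_r=1$.

\begin{lemma}\label{ext}
Problem (\ref{stat}) has continuous solutions $V^-_{p,q}\le V^+_{p,q}$ in $D_r$ which equal $\ell_{p,q}$ on the lid and are extremal in the following sense. Every supersolution which is at least $\ell_{p,q}$ on the lid lies above $V^-_{p,q}$. Every subsolution which is at most $\ell_{p,q}$ on the lid lies below $V^+_{p,q}$. Moreover
$$|V^\pm_{p,q}-\ell_{p,q}|\le(G+|q|+1)\,\omega_r,\qquad |V^\pm_{p,q}(x)-V^\pm_{p,q}(0)|\le Cr^{1-\alpha}|x|^\alpha\ \hbox{ in }B^+_{r/4}(0),$$
where $\alpha\in(0,1)$ depends only on $n,\lambda,\Lambda$, and $C$ also on $G$ and on a bound for $|p|+|q|$.
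\end{lemma}

The proof is in the Appendix. By extremality, $V^\pm_{p,q}$ are nonincreasing in $q$. We define
$$Q_r^-(p;g)=\inf\{q:V^-_{p,q}(0)\le0\},\qquad Q_r^+(p;g)=\sup\{q:V^+_{p,q}(0)\ge0\}.$$
For either sign,
\begin{equation}\label{sign}
q<Q_r^\pm(p;g)\quad\Longrightarrow\quad V^\pm_{p,q}(0)\ge0 .
\end{equation}
If $q<-G$, then $\ell_{p,q}+\eta\omega_r$ is a strict subsolution at every height for small $\eta>0$, so $V^-_{p,q}(0)>0$. With the symmetric statement and $V^-\le V^+$, this gives $-G\le Q_r^-\le Q_r^+\le G$. Subtracting $\eta x_n$ from a function adds $\eta$ to its normal derivative and does not change its values on $\dO$. Therefore
\begin{equation}\label{Qlip}
|Q_r^\pm(p;g)-Q_r^\pm(p;\tilde g)|\le\|g-\tilde g\|_\infty .
\end{equation}
Also $Q^\pm_r(p+e;g)=Q_r^\pm(p;g(x',z+e\cdot x'))$. By (\ref{Qlip}) and {\bf (G3)}, the functions $p\mapsto\E Q_r^\pm(p;g)$ are $K$-Lipschitz. We fix a sequence $r_j\to\infty$ along which both converge locally uniformly, and we define
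$$\mu_\pm(p)=\lim_{j\to\infty}\E Q^\pm_{r_j}(p;g).$$
Theorem~\ref{dyn} will show that the limits do not depend on the sequence. The reflected data satisfy our assumptions and $\check Q_r^\pm(p)=-Q_r^\mp(-p)$. So the last sentence of Proposition~\ref{key} follows from the rest.

\begin{lemma}\label{avg}
For $\eta,\beta>0$ there exists $N$ such that the following holds for all $r,p$ and either sign. With probability at least $1-\beta$, there is $y\in\Z^{n-1}$ with $|y|\le N$ and
$$Q_r^\pm(p;g(\cdot+y,\cdot))>\E Q_r^\pm(p;g)-\eta .$$
\end{lemma}

\pf By {\bf (G2)} and (\ref{Qlip}), $Q=Q^\pm_r(p;g)$ depends on finitely many $\xi_{ij}$ and is $K$-Lipschitz for the supremum distance. By Austin's theorem (see the Appendix), there is a set $S$ of at most $k$ indices such that $f=\E(Q\,|\,\xi_S)$ satisfies $\E|Q-f|\le\eta\beta/2$. The number $k$ does not depend on $r$ or $p$. Let $Q_y,f_y$ be the translates of $Q,f$, and let $Y=\{y\in\Z^{n-1}:|y|\le N\}$. Each $f_y$ is independent of all but at most $k^2$ of the $f_{\tilde y}$. Hence
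$$\E\Big|\frac1{\#Y}\sum_{y\in Y}Q_y-\E Q\Big|\le\frac{\eta\beta}2+\frac{Gk}{\sqrt{\#Y}}\le\eta\beta$$
for $N$ large. We conclude by Markov's inequality.\sn

\subsection{Good boxes}

From now on $\sigma$, $p_0$ and $q_*$ are fixed, and we treat (i) and (ii) together. We write $\mu,Q,V$ with the sign $-$ in case (i), and with the sign $+$ in case (ii). The parameters $\tau$ and $c$ play no role in case (ii). Constants $C$ depend only on $n,\lambda,\Lambda,G,K,p_0$.

Let $R>0$ and $0<\delta<1$. A pair $(y,\ell)$, with $y\in\Z^{n-1}$ and $\ell$ affine, is called \emph{good} if
\begin{equation}\label{gain}
u(\cdot,0)>\ell+\delta R\quad\hbox{in }B^+_{\delta R}(y)
\end{equation}
for every supersolution $u$ of (\ref{E}) of the following type:
\begin{itemize}
\item in case (i), $u\ge\ell+ct$ in $B_R^+(y)\times[-\tau R^{2-\sigma},0]$;
\item in case (ii), $u\ge\ell$ in $B_R^+(y)\times[-T,0]$ for some $T\ge1$, and $u\ge\ell+C_0R$ for $t<1-T$.
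\end{itemize}
Otherwise the pair is \emph{bad}. Replacing $u$ by its minimum with the supersolution $\ell+C(2R-x_n)$, we may restrict to uniformly bounded $u$. By the stability of supersolutions, the set of $g$ for which a pair is bad is then closed in case (i), and a countable union of closed sets in case (ii). It depends only on the $\xi_{ij}$ with $|i-y|\le R+K$. We denote by $\beta(R,\delta,q,c)$ the probability that $(0,\ell_{p_0,q})$ is bad.

\emph{Every pair whose slope is in $\mathcal C(p_0,q)$ is bad with probability at most $\beta(R,\delta,q,c)$.} Indeed, we may assume $y=0$. Let $(p_1,q_1)$ be the slope of $\ell$, and apply {\bf (G3)} with $\psi(x')=\ell(x',0)-p_0\cdot x'$. If $u$ is a supersolution for $g$, then $\tilde u=u-\ell+\ell_{p_0,q}$ satisfies
$$\sigma\tilde u_t+\dn\tilde u\ge g(x',\tilde u+\psi)+q-q_1\ge g'(x',\tilde u).$$
So if $(0,\ell)$ is bad for $g$, then $(0,\ell_{p_0,q})$ is bad for $g'$.

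Let $-G-1\le q\le G$, $\delta R\ge n$ and $\varrho\ge CR$. We fix a $\delta/8$-net of the compact set $\mathcal C(p_0,q)$, and let $\mathcal N(\varrho)$ be the set of pairs $(y,\ell)$ whose slope is in this net and such that
$$y\in\lfloor\delta R/n\rfloor\Z^{n-1},\qquad\ell(y)\in(\delta R/8)\Z,\qquad|y|+|\ell(y)|\le2\varrho .$$
It has at most $C\delta^{-2n}(\varrho/R)^n$ elements.

\begin{lemma}\label{touch}
Let $x_0\in\dO$, and let $\ell_1$ be affine with slope in $\mathcal C(p_0,q)$ and $|x_0|+|\ell_1(x_0)|\le\varrho$. Assume that all pairs of $\mathcal N(\varrho)$ with $|y-x_0|\le\delta R$ are good. Then $u(x_0,0)>\ell_1(x_0)$ for every supersolution $u$ such that
\begin{itemize}
\item in case (i), $u\ge\ell_1+ct-\delta R/4$ in $B^+_{2R}(x_0)\times[-\tau R^{2-\sigma},0]$;
\item in case (ii), $u\ge\ell_1-\delta R/4$ in $B^+_{2R}(x_0)\times[-T,0]$ for some $T\ge1$, and $u\ge\ell_1+C_0R$ for $t<1-T$.
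\end{itemize}
\end{lemma}

\pf There is $(y,\ell)\in\mathcal N(\varrho)$ with $|y-x_0|\le\delta R$ and $|\ell-\ell_1+\delta R/2|\le\delta R/4$ in $B_R^+(y)$. By (\ref{gain}), $u(x_0,0)>\ell(x_0)+\delta R>\ell_1(x_0)$.\sn

In the next two subsections we bend planes by means of
$$\Psi(x)=2-4|x'|^2-\kappa x_n(2-x_n),$$
where $\kappa\ge4$ is fixed so that $\M^-(D^2\Psi)>6$. We have $\Psi(0)=2$ and $\Psi\le2$ in $B_1^+(0)$. Furthermore $\Psi\le-2$ both on the half-sphere $|x|=1$ and on the lid of $D_1$, and $\dn\Psi=2\kappa$ on $\dO$.

\subsection{The first scale}

\begin{lemma}\label{first}
There exist $q_0\in(q_*,\mu(p_0))$ and $\delta_*\in(0,1)$ with the following property. For every $\beta_0>0$, one can find arbitrarily large $R$, and $\tau\ge1$, such that $\beta(R,\delta_*,q_0,0)\le\beta_0$.
\end{lemma}

\pf Let $C_2=2\kappa+16K$. We fix $\eta\in(0,1)$ so small that $q_0=q_*+\eta$ and $\tilde q=q_0+C_2\eta$ satisfy $\tilde q<\mu(p_0)-2\eta$. We write $\ell=\ell_{p_0,q_0}$ and take $r=r_j$ large and $R=2r$.

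\step{1} The function $\eta r\Psi(x'/r,0)$ is $16\eta$-Lipschitz for $|x'|\le R$. We extend it to a function $\psi$ on $\R^{n-1}$ with the same Lipschitz constant, and we take $g'$ from {\bf (G3)}. If $u$ is a supersolution for $g$ in $B_R^+(0)$, then
$$\tilde u=u-\eta r\Psi(x/r)-C_2\eta x_n$$
is a supersolution for $g'$. Indeed $\M^-(D^2\Psi)\ge0$, and
$$\sigma\tilde u_t+\dn\tilde u\ge g(x',\tilde u+\psi)-2\kappa\eta+C_2\eta\ge g'(x',\tilde u).$$

\step{2} By Lemma~\ref{avg}, there is $N$, independent of $r$, such that with probability at least $1-\beta_0/2$ some $y\in\Z^{n-1}$ with $|y|\le N$ satisfies $Q_r(p_0;g'(\cdot+y,\cdot))>\tilde q$. We work on this event. Let $V$ be the extremal solution for $g'$ in $y+D_r$, with data $\ell_{p_0,\tilde q}(\cdot-y)$. By (\ref{sign}), $V(y)\ge0$. For $r$ large we have $\Psi(x/r)\le-1$ on the lid of $y+D_r$. So if $u\ge\ell$, then on this lid
$$\tilde u\ge\ell_{p_0,\tilde q}+\eta r\ge V .$$
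In case (i), suppose for the moment that $u\ge\ell$ does not depend on time. Then $\tilde u\ge V$ in $y+D_r$, because $V$ is minimal. In case (ii), the bounds of Lemma~\ref{ext} and the choice of $C_0$ give $\tilde u\ge V$ for $t<1-T$, hence for all $t$ by comparison.

In both cases, if $\delta_*$ is small and $\delta_*R\ge N$, the H\"older estimate gives in $B^+_{\delta_*R}(0)$
$$u-\ell\ge\eta r-C\delta_*^\alpha r-C\delta_*R>\delta_*R .$$
The choice of $\delta_*$ depends on $\eta$ but not on $\beta_0$. This proves the lemma in case (ii).

\step{3} In case (i) we now keep $R$ fixed. The event that $(0,\ell)$ is bad decreases with $\tau$. Suppose that it occurs for every $\tau$, and let $u_\tau\ge\ell$ be uniformly bounded supersolutions violating (\ref{gain}). As in \cite[Section 5]{BDL}, we rescale time and consider $u_\tau(x,\tau R^{2-\sigma}s)$ for $s\in[-1,0]$. The lower half-relaxed limit as $\tau\to\infty$, evaluated at $s=0$, is a supersolution of (\ref{stat}). It lies above $\ell$ and violates (\ref{gain}). By Step 2 this has probability at most $\beta_0/2$. Therefore $\beta(R,\delta_*,q_0,0)\le\beta_0$ for $\tau$ large.\sn

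\subsection{The induction}

Bad boxes are crossed by means of the function
$$S=\rho^\gamma,\qquad\rho(x)=\langle x\rangle+(K+1)x_n,\qquad\langle x\rangle=(1+|x|^2)^{1/2}.$$
We have $D^2S=\gamma\rho^{\gamma-1}\big(D^2\langle x\rangle-(1-\gamma)\rho^{-1}D\rho\otimes D\rho\big)$. The matrix $D^2\langle x\rangle$ is nonnegative with trace at least $1/\rho$, and $|D\rho|\le K+2$. So we can fix $\gamma\in(\frac12,1)$ such that $\M^-(D^2S)\ge0$ in $\Ob$. The derivatives $DS$ and $D^2S$ are bounded, and on $\dO$
\begin{equation}\label{spike}
\dn S+K|D'S|\le-\gamma\rho^{\gamma-1},\quad\hbox{which is less than $-\frac13$ when $|x|\le1$.}
\end{equation}
We set $m=2+2/(1-\gamma)$ and $C_1=2\kappa+8K$.

\begin{lemma}\label{ind}
There exist $\bar\delta,m_1>0$, depending only on $n,\lambda,\Lambda,G,K,p_0$, with the following property. Let $\delta\le\bar\delta$, $\delta R\ge n+K$, $\tau\ge1$, and
$$R'=\delta^{-m}R,\qquad q'=q-C_1\delta,\qquad c'=c-6\sigma\delta/\tau .$$
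Assume that $-G-1\le q'\le q\le G$ and, in case (i), that $0\le c'\le c\le\sigma/\tau$. Then
$$\beta(R',\delta/2,q',c')\le\delta^{-2m_1}\beta(R,\delta,q,c)^2 .$$
\end{lemma}

\pf {\bf 1.} Let $\varrho=(|p_0|+3)R'$. The set $\mathcal N(\varrho)$ associated with $(R,\delta,q)$ has at most $\delta^{-m_1}$ elements. Two pairs whose centers are more than $4R$ apart are independent. So, outside an event of probability $\delta^{-2m_1}\beta(R,\delta,q,c)^2$, there is $y_*\in\dO$ with $|y_*|\le2\varrho$ such that all bad pairs of $\mathcal N(\varrho)$ have their centers within $4R$ of $y_*$. We show that $(0,\ell)$, where $\ell=\ell_{p_0,q'}$, is then good for the parameters $(R',\delta/2,c')$.

\step{2} Define
$$\Sigma(x)=(6G+6)\,\delta^{-2}R\;S\big(\delta^2(x-y_*)/R\big).$$
In $B^+_{R'}(0)$ we have $|D^2\Sigma|\le C\delta^2/R$ and, for small $\delta$,
$$0\le\Sigma\le C\delta^{(m-2)(1-\gamma)}R'=C\delta^2R'\le\delta R'/2 .$$
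In case (i) we use the test function
$$\phi(x,t)=\ell(x)+c't+\delta R'\Big(\Psi(x/R')+\frac{6t}{\tau R'^{\,2-\sigma}}\Big)+\Sigma(x),$$
and in case (ii) the same function without the two terms containing $t$. By the choice of $\kappa$ and $\gamma$,
\begin{equation}\label{strict}
(1-\sigma)\phi_t+F(D^2\phi)<0 .
\end{equation}
Let $u$ be a supersolution as in the definition of a good pair at the scale $R'$. Since $\phi(\cdot,0)\ge\ell+\delta R'$ in $B^+_{\delta R'/2}(0)$, it suffices to prove that $u\ge\phi$.

\step{3} Suppose that $u-\phi$ has a negative minimum $-h$, attained at $(x_0,t_0)$. At this point the bracket in the definition of $\phi$ is at least $-\frac12$. Hence $|x_0|\le(1-1/C)R'$, so that $B^+_{2R}(x_0)\subset B^+_{R'}(0)$. In case (i) we also get $t_0\ge-\frac12\tau R'^{\,2-\sigma}$. In case (ii) we have $t_0\ge1-T$, because $\phi\le\ell+3\delta R'<\ell+C_0R'$.

Let $\ell_1$ be the tangent plane to $\phi(\cdot,t_0)-h$ at $x_0$, and let $(p_1,q_1)$ be its slope. We have $\ell_1(x_0)=u(x_0,t_0)$, and this number differs from $\ell(x_0)$ by at most $R'$. Thus $|x_0|+|\ell_1(x_0)|\le\varrho$.

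By (\ref{strict}), $x_0\in\dO$ and $\sigma\phi_t+q_1\ge-G$. Since $\sigma\phi_t\le1$, this yields $q_1\ge-G-1$. On the other hand, by the choice of $C_1$,
$$q_1+K|p_1-p_0|\le q+(\dn\Sigma+K|D'\Sigma|)(x_0).$$
In view of (\ref{spike}), this has two consequences. First, $(p_1,q_1)\in\mathcal C(p_0,q)$. Second, $|x_0-y_*|>\delta^{-2}R$, for otherwise $q_1\le G-(2G+2)$. So all pairs of $\mathcal N(\varrho)$ with $|y-x_0|\le\delta R$ are good.

\step{4} In $B^+_{2R}(x_0)$, Taylor's formula gives $|\phi(\cdot,t_0)-h-\ell_1|\le C\delta^2R$. In case (i) with $\sigma=1$ we have $\phi_t=c$. In case (i) with $\sigma=0$, $\phi$ varies by $6\delta^{m+1}R$ during a time $\tau R^2$. Since $u\ge\phi-h$, the function $u(\cdot,t_0+\cdot)$ satisfies the hypothesis of Lemma~\ref{touch} when $\delta$ is small. The same is true in case (ii), where for $t<1-T$ we have $u\ge\ell+C_0R'\ge\ell_1+C_0R$ in $B^+_{2R}(x_0)$. Lemma~\ref{touch} gives $u(x_0,t_0)>\ell_1(x_0)$, a contradiction.\sn

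\noindent{\bf Proof of Proposition~\ref{key}.} Take $q_0,\delta_*$ from Lemma~\ref{first}. Choose $\delta_0\le\min(\bar\delta,\delta_*/48)$ with $2C_1\delta_0\le q_0-q_*$, and set $\beta_0=\frac12(\delta_0/2)^{2m_1}$. Lemma~\ref{first} provides $R_0\ge(n+K)/\delta_0$ and $\tau$. Let $c_0=\sigma\delta_*/(2\tau)$. In case (i), the inequality $u\ge\ell+c_0t$ implies $u\ge\ell-\delta_*R_0/2$ on the cylinder of scale $R_0$. By stationarity in $z$, we obtain in both cases $\beta(R_0,\delta_0,q_0,c_0)\le\beta_0$. Define
$$\delta_k=2^{-k}\delta_0,\qquad R_{k+1}=\delta_k^{-m}R_k,\qquad q_{k+1}=q_k-C_1\delta_k,\qquad c_{k+1}=c_k-6\sigma\delta_k/\tau .$$
Then $q_k\ge q_*$, $c_k\ge c:=\sigma\delta_*/(4\tau)$ and $\delta_kR_k\ge n+K$. By Lemma~\ref{ind}, the numbers $b_k=\delta_{k+1}^{-2m_1}\beta(R_k,\delta_k,q_k,c_k)$ satisfy $b_{k+1}\le b_k^2$, and $b_0\le\frac12$. Hence
$$\beta(R_k,\delta_k,q_k,c_k)\le2^{-2^k}.$$
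The set $\mathcal N(R_{k+1}^4)$ associated with $(R_k,\delta_k,q_k)$ has only $e^{O(k^2)}$ elements. By the Borel--Cantelli lemma, almost surely all its pairs are good for all large $k$. Given $R$ large, we choose $k$ with $R_k\le R<R_{k+1}$ and apply Lemma~\ref{touch} at the scale $R_k$. Its hypothesis holds because $\delta_kR_k\ge1$, $\mathcal C(p_0,q_*)\subset\mathcal C(p_0,q_k)$ and $ct\ge c_kt$ for $t\le0$.\sn

\section{The set of boundary ergodic costs}\label{Serg}

We return to the stationary problem (\ref{stat}).

\begin{theor}\label{erg}
Almost surely, the following holds for all $p\in\R^{n-1}$ and $\mu\in\R$.
\begin{enumerate}
\item[(i)] If $\mu_-(p)<\mu<\mu_+(p)$, then (\ref{stat}) has a continuous solution $v$ such that $|v-\ell_{p,\mu}|\le C(1+|x|)^{1/2}$ for some random constant $C$.
\item[(ii)] If (\ref{stat}) has a locally bounded supersolution $v=\ell_{p,\mu}+o(|x|)$, then $\mu\ge\mu_-(p)$. If it has such a subsolution, then $\mu\le\mu_+(p)$.
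\end{enumerate}
\end{theor}

We need a sublinear barrier. Let $\tilde\rho(x)=\langle x\rangle+\kappa'x_n$. We have $D^2\tilde\rho\le I/\langle x\rangle$ and $|D\tilde\rho|^2/\tilde\rho\ge\kappa'^2/((1+\kappa')\langle x\rangle)$ in $\Ob$. So we can fix $\kappa'$ large such that the functions
$$h_A(x)=\big(A\,\tilde\rho(x/A)\big)^{1/2},\qquad A\ge1,$$
satisfy $\M^+(D^2h_A)<0$. With $\Theta(x)=A+|x|$, they also satisfy
\begin{equation}\label{hA}
C^{-1}\Theta^{1/2}\le h_A\le C\Theta^{1/2},\qquad|Dh_A|\le C\Theta^{-1/2},\qquad|D^2h_A|\le C\Theta^{-3/2}.
\end{equation}

\begin{lemma}\label{trap}
Almost surely, the following holds. Let $q<\mu_+(p)$, $\ell=\ell_{p,q}$, $C_*>0$ and $j\in\{0,1\}$. If $A$ is large enough, then every continuous supersolution of (\ref{E}) in $\Ob\times[0,\infty)$ such that $u\ge\ell-jh_A-C_*(1+t)$ satisfies $u>\ell-(j+1)h_A$.
\end{lemma}

\pf Choose rational $p_0$ and $q_*\ge-G-1$ with $q+K|p-p_0|<q_*<\mu_+(p_0)$, and let $\phi=\ell-(j+1)h_A$. We have $u-\phi\ge h_A-C_*(1+t)$. So if the conclusion fails, $u$ touches $\phi$ for a first time $t_0\ge1$, at some point $x_0$. Since $F(D^2\phi)<0$, we have $x_0\in\dO$ and $\dn\phi(x_0)\ge-G$.

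Let $\ell_1$ be the tangent plane to $\phi$ at $x_0$, and let $R=\Theta(x_0)^{1/3}$. If $A$ is large, (\ref{hA}) shows that the slope of $\ell_1$ is in $\mathcal C(p_0,q_*)$ and that $|x_0|+|\ell_1(x_0)|\le R^4$. It also shows that, in $B^+_{2R}(x_0)$, we have $u\ge\ell_1-\frac14$ for $t\le t_0$ and $u\ge\ell_1+C_0R$ for $t<1$. This contradicts Proposition~\ref{key}(ii) with $T=t_0$.\sn

\noindent{\bf Proof of Theorem~\ref{erg}.} (i) We take $\sigma=0$ and $\ell=\ell_{p,\mu}$. Let $U_1$ be the solution of (\ref{E}) with initial data $\ell$. For $A\ge1$ and $j\in\{0,1\}$, the functions $\ell\pm(jh_A+Ce^{-x_n}+C't)$ are super- and subsolutions, with $C,C'$ independent of $A$. In particular $|U_1-\ell|\le C_*(1+t)$. Lemma~\ref{trap} and its reflected version give $|U_1-\ell|\le h_A$ for some $A$.

By the H\"older estimates recalled in the Appendix, $\underline v=\liminf_{t\to\infty}U_1(\cdot,t)$ is continuous, and it is a supersolution of (\ref{stat}). Let $U_2$ be the solution of (\ref{E}) with initial data $\underline v$. By comparison, $U_2$ is nonincreasing in time and $U_2\ge\ell-h_A-C_*(1+t)$. Lemma~\ref{trap} gives $U_2\ge\ell-2h_A$. Thus $U_2(\cdot,t)$ converges locally uniformly to a solution $v$ of (\ref{stat}) with $|v-\ell|\le2h_A$.

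(ii) The supersolutions $\e v(x/\e)$ converge locally uniformly to $\ell_{p,\mu}$. By Step 2 of the proof of Theorem~\ref{hom}, $\ell_{p,\mu}$ is a supersolution of (\ref{lim}). The test function $\ell_{p,\mu}-\eta x_n+x_n^2$ gives $\mu+\eta\ge\mu_-(p)$ for every $\eta>0$. The second assertion follows by reflection.\sn

The next result shows that the hysteresis does survive in the limit, in all dimensions and at all slopes.

\begin{theor}\label{long}
Let $F(M)=-{\rm Tr}\,M$, and let $g$ be given by (\ref{phase}) with $\{\chi>0\}=\{|x'|<\frac14\}$. For every $p$, we have $\mu_-(p)\to-\infty$ and $\mu_+(p)\to+\infty$ as $b\to\infty$.
\end{theor}

\pf The fields $g$ and $\check g$ have the same law. By Theorem~\ref{erg}(ii), it is therefore enough to construct, for given $H>0$ and all large $b$, a supersolution $\ell_{p,-H}+O(1)$.

\step{1} Let $H'>0$ and $\bar\chi=\sum_i\chi(\cdot-i)$. By the Lax--Milgram lemma and elliptic regularity, for each $M>0$ there is a bounded, $\Z^{n-1}$-periodic harmonic function $w_M\in C^1(\Ob)$ such that
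$$\dn w_M+M\bar\chi w_M=H'\quad\hbox{on }\dO .$$
It is nonnegative and decreases with $M$. Let $w$ be its limit on $\dO$, which is upper semicontinuous. Integrating the boundary condition over a period shows that $w=0$ almost everywhere in $B=\{|x'|\le\frac14\}$.

We have $\partial_{x_n}w_M\ge-H'$ on $\dO$, hence in $\O$. Therefore $w\le P_s*w+H's$, where $P_s$ is the Poisson kernel. At a point $x'\in B$, the Poisson mass of $B$ has lower limit at least $\frac12$ as $s\to0$. This gives $w(x')\le\frac12w(x')$, so $w=0$ everywhere in $B$. By Dini's theorem we can fix $M$ such that $0\le w_M\le1$ in $B$.

\step{2} Choose $c_i\in[0,2\pi)$ with $p\cdot i+c_i+\theta_i=-\pi/2$ modulo $2\pi$. Let $\zeta$ be a smooth radial function supported in $\{|x|<\frac12\}$ and equal to $1$ in $\{|x|\le\frac13\}$. The bounded function
$$v_1(x)=\sum_i\zeta(x-i)\big(c_i-p\cdot(x'-i)\big)$$
vanishes for $x_n\ge\frac12$ and satisfies $\dn v_1=0$ and $|\Delta v_1|\le C_p$, where $C_p$ depends only on $n$ and $p$. Let $v_2=C_p(x_n-x_n^2/2)$ for $x_n\le1$, and $v_2=C_p/2$ for $x_n\ge1$. We apply Step 1 with $H'=H+C_p$ and set
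$$v=\ell_{p,-H}+v_1+v_2+w_M .$$
Then $\Delta v\le0$ and $\dn v=-M\bar\chi w_M\ge-M\bar\chi$. On $i+B$ we have $\sin(v+\theta_i)=-\cos w_M\le-\frac12$. Hence $\dn v\ge g(x',v)$ as soon as $b\ge2M$.\sn

\section{Asymptotic behavior under a dynamical boundary condition}\label{Sdyn}

We finally consider
\begin{equation}\label{dynpb}
F(D^2w)=0\quad\hbox{in }\O\times(0,\infty),\qquad w_t+\dn w=g(x',w)\quad\hbox{on }\dO\times(0,\infty),
\end{equation}
with initial data $\ell_{p,q}$. The functions $\ell_{p,q}\pm(G+|q|)t$ are a supersolution and a subsolution, and by a solution we mean a continuous one lying between them. For the Laplacian and $p=0$, this is equation (\ref{line}) with $h(\cdot,0)=0$.

\begin{theor}\label{dyn}
Fix $p$ and $q$. Almost surely, the solution $w$ of (\ref{dynpb}) has the following behavior at every $x\in\Ob$.
\begin{enumerate}
\item[(i)] If $q>\mu_-(p)$, then $\sup_tw(x,t)<\infty$. If $q<\mu_+(p)$, then $\inf_tw(x,t)>-\infty$.
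\item[(ii)] If $q<\mu_-(p)$, then $\liminf_{t\to\infty}w(x,t)/t\ge c$. If $q>\mu_+(p)$, then $\limsup_{t\to\infty}w(x,t)/t\le-c$. Here $c=c(p,q)>0$ is deterministic.
\end{enumerate}
\end{theor}

\pf Part (i) is Lemma~\ref{trap} with $\sigma=1$ and $j=0$, together with its reflected version.

For (ii), by reflection it suffices to treat the case $q<\mu_-(p)$. Choose $q_*\ge-G-1$ with $q<q_*<\mu_-(p)$, and take $\tau,c$ from Proposition~\ref{key}(i) with $\sigma=1$ and $p_0=p$. We claim that, for all large $A$,
$$w>\phi:=\ell_{p,q}+ct-h_A\quad\hbox{in }\Ob\times[0,A].$$
We have $w-\phi\ge h_A-Ct$. If the claim fails, $w$ touches $\phi$ for a first time $t_0\le A$ at some point $x_0$, and $t_0\ge\Theta(x_0)^{1/2}/C$. Since $F(D^2\phi)<0$, we have $x_0\in\dO$ and $\dn\phi\ge-G-c\ge-G-1$ there.

Let $R=\Theta(x_0)^{1/3}$, and let $\ell_1$ be the tangent plane to $\phi(\cdot,t_0)$ at $x_0$. For $A$ large we have $t_0\ge\tau R$ and $|x_0|+|\ell_1(x_0)|\le R^4$. By (\ref{hA}), the slope of $\ell_1$ is in $\mathcal C(p,q_*)$, and
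$$w\ge\ell_1+c(t-t_0)-\tfrac14\quad\hbox{in }B^+_{2R}(x_0)\times[t_0-\tau R,t_0].$$
This contradicts Proposition~\ref{key}(i). Taking $t=A$ in the claim gives $w(x,A)\ge cA-O(A^{1/2})$.\sn

\section{Appendix}

\subsection{A comparison argument for the hysteresis law}

\begin{lemma}\label{comp}
Let $u$ be a bounded upper semicontinuous subsolution and $v$ a bounded lower semicontinuous supersolution of (\ref{lim}) in $\Ob\times[0,T)$. If $u\le v$ at $t=0$, then $u\le v$.
\end{lemma}

\pf Suppose not, and choose $\eta>0$ such that $\tilde u=u-\eta T^2/(T-t)$ exceeds $v$ somewhere. Let $\vartheta:\R\to[0,1]$ be smooth, with $\vartheta(a)=0$ for $a\le-\eta$ and $\vartheta(a)=1$ for $a\ge0$. Set
$$m_0(p,a)=\vartheta(a)\mu_-(p)+(1-\vartheta(a))\mu_+(p).$$
Since $\mu_-\le\mu_+$, the definitions show that $\tilde u$ satisfies
$$\tilde u_t+F(D^2\tilde u)\le-\eta,\qquad\dn\tilde u\le m_0(D'\tilde u,\tilde u_t),$$
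while $v$ satisfies $\dn v\ge m_0(D'v,v_t)$, all in the viscosity sense. We are thus reduced to a bounded Lipschitz boundary condition, and we use a test function of the type introduced in \cite{B}.

For small $\varsigma>0$, let $m$ be smooth, with $|m-m_0|\le\varsigma/4$ and $|Dm|\le L$, where $L\ge2$. Set
$$\Pi(z,a)=\frac{|z'|^2+a^2+L^2z_n^2}{2\alpha}-z_n\,m\Big(\frac{z'}\alpha,\frac a\alpha\Big),\qquad\pi(x)=\varsigma e^{-x_n}+\varsigma^2\big(\langle x'\rangle+\langle x_n\rangle\big).$$
A direct computation shows that $-\Pi_{z_n}-m(D'\Pi,\Pi_a)$ is nonnegative for $z_n\le0$ and nonpositive for $z_n\ge0$. For small $\varsigma$ and then small $\alpha$, the function
$$\tilde u(x,t)-v(y,s)-\Pi(x-y,t-s)-\pi(x)-\pi(y)$$
has a positive maximum, attained at a point where $t,s>0$. Since $\dn\pi=\varsigma$ and $|D'\pi|\le\varsigma^2$, the boundary inequality for $\tilde u$ fails strictly if $x\in\dO$, and the one for $v$ fails strictly if $y\in\dO$. So both interior inequalities hold, with the same time derivative. As $\Pi$ depends only on the differences of the variables, \cite[Theorem 3.2]{CIL} provides spatial Hessians with $X\le Y+C\varsigma I$. Subtracting the inequalities gives $\eta\le C\varsigma$, which is false for small $\varsigma$.\sn

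\subsection{The known results that we use}

\noindent{\bf Comparison and existence for (\ref{E}).} If $u$ is a subsolution and $v$ a supersolution, then $w=u-v$ satisfies
$$(1-\sigma)w_t-\M^+(D^2w)\le0,\qquad\sigma w_t+\dn w\le K|w| .$$
This is standard \cite{B,CIL}. It follows from the doubling argument above, with $m(p,a)=\bar m-\sigma a$ for a suitable constant $\bar m$. One then compares $w$ with $\varsigma e^{Ct}(1+|x|^2)(1+e^{-3Kx_n})$ if $\sigma=0$, and with $\varsigma e^{Ct}(1+\omega_r/r)$ if $\sigma=1$. This gives the comparison principle in $D_r\times[-T,0]$, for data ordered on the lid and at the initial time. For $\sigma=0$ it also gives comparison in the half-space, for functions of at most linear growth, and existence follows by Perron's method.

\smallskip
\noindent{\bf H\"older estimates} \cite{MS,LZ}. If $v$ is continuous, $F(D^2v)=0$ in $B_1^+(0)$ and $\dn v=f$ on the flat part of the boundary, then
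$$\|v\|_{C^{0,\alpha}(B^+_{1/2}(0))}\le C(\|v\|_\infty+\|f\|_\infty),$$
with $\alpha,C$ depending only on $n,\lambda,\Lambda$. The corresponding estimate for $v_t+F(D^2v)=0$ in half-cylinders is in \cite{ChM}.

\smallskip
\noindent{\bf Austin's theorem} \cite{Au}. Let $(X,d)$ be a compact metric space, endowed with a probability measure whose support is connected and locally connected. For every $\eta>0$ there is an integer $k$ with the following property. For every $N$, and every $f:X^N\to\R$ which is $1$-Lipschitz for the distance $\max_id(\xi_i,\tilde\xi_i)$, there is $S\subset\{1,\dots,N\}$ with $\#S\le k$ and $\E|f-\E(f\,|\,\xi_S)|<\eta$ under the product measure.

\subsection{Proof of Lemma~\ref{ext}}

We construct $V^-$; the function $V^+$ is obtained by reflection. Write $\ell=\ell_{p,q}$ and $C_3=G+|q|+1$. The functions $\ell\pm C_3\omega_r$ are a strict supersolution and a strict subsolution, and they remain so after the addition of any constant. In particular, every supersolution $v$ of (\ref{stat}) with $v\ge\ell$ on the lid satisfies $v\ge v_0:=\ell-C_3\omega_r$. Define $v_{k+1}$ as the solution of
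$$F(D^2v_{k+1})=0,\qquad\dn v_{k+1}+Kv_{k+1}=g(x',v_k)+Kv_k,\qquad v_{k+1}=\ell\ \hbox{ on the lid}.$$
This problem has a comparison principle, proved as above with the barrier $\varsigma\omega_r$. It is solved by Perron's method between $\ell\pm C_3\omega_r$. Since $z\mapsto g(x',z)+Kz$ is nondecreasing, induction gives
$$v_k\le v_{k+1}\le\min(v,\ell+C_3\omega_r)$$
for every $v$ as above. The $v_k$ are equicontinuous, by the H\"older estimate away from the lid and by the barriers near it. Their limit $V^-$ is therefore a continuous solution, and it is minimal. Since $|\dn V^-|\le G$, rescaling the H\"older estimate gives the last inequality of the lemma.\sn

\end{document}
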